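\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\Hd}{\mathcal H^d}
\newcommand{\spt}{\operatorname{spt}}

\begin{document}

\title{Roughness Bounds for Area Minimizers of Arbitrary Codimension\\ in Random Riemannian Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove lower bounds on the transversal fluctuations of $d$-dimensional area minimizers mod~$2$ in a random Riemannian metric on $\R^{d+n}$ generated by a Gaussian field. The bounds hold for $d\le4$ and every codimension $n$, without isotropy or weak disorder. A minimizer spanning a flat boundary of size $L$ has most of its bulk at height at least of order $L^{(4-d)/(4+n)}$ if $d\le 3$, and at least of order $(\log L)^{1/(4+n)}$ in the critical dimension $d=4$. Moreover, almost surely, the area density of minimizers in slabs of fixed width tends to zero, uniformly over all boundary conditions and all planes. The proofs rest on a response inequality obtained by shearing the noise. The same inequality bounds the magnetization of the four-dimensional random-field $O(N)$ model by $C(\log L)^{-1/4}$, uniformly in boundary conditions and temperature.
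\end{abstract}

\section{Introduction}

A basic question about a minimal surface in a heterogeneous medium is whether it stays close to a plane. For hypersurfaces in periodic media, minimizers that do so exist in every direction \cite{Moser,CdlL}. For random media the question goes back to the study of domain walls in impure magnets \cite{HH} and to Kesten's higher-dimensional first-passage percolation \cite{Kesten}. The physics literature predicts that a $d$-dimensional surface is rough for $d\le4$, with a power law below four dimensions and a power of the logarithm in dimension four; see \cite{Fisher} and the discussion in \cite{DEHP}.

Recently, much of this picture has been established for a harmonic approximation. Dembin, Elboim, Hadas and Peled \cite{DEHP} consider graphs $\varphi:\Z^d\to\R^n$ that minimize a Dirichlet energy plus a random potential. In a box of size $L$, they show that a positive fraction of the heights is at least of order $L^{(4-d)/(4+n)}$ for $d\le3$, and at least of order $(\log\log L)^{1/(4+n)}$ for $d=4$. They also prove upper bounds, and localization for $d\ge5$. Strongly correlated potentials are treated in \cite{DEP}, and separation estimates for interfaces in correlated copies of the environment are given in \cite{Su}.

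Less is available for the area functional itself. Homogenization and energy fluctuations of interfaces are studied in \cite{Morfe,BR}, and \cite{BR} gives a planar ergodic example without plane-like minimizing sequences. Localization of lattice interfaces in high dimensions is proved in \cite{BGP}. Results for $d=1$, that is, for geodesics, include \cite{LNP,BW,LW}. The method of \cite{DEHP} starts from an exact identity for the change of energy under a shear, which is special to quadratic energies. An area minimizer need not be a graph, may have singularities and arbitrary topology, and obeys no such identity. This paper proves delocalization for area minimizers in all dimensions $d\le4$ and all codimensions.

Our argument combines three known ideas. The first is that a shear preserves the law of the noise. This is the statistical tilt symmetry of \cite{SVBO,DEHP}; an approximate version for geodesics appears in \cite{BD}. The second is that averaging two opposite deformations leaves only a second-order cost, as in the Mermin--Wagner arguments of \cite{Pfister,AW,DHP}. The third is the observation of Schwartz and Soffer \cite{SS} that, for Gaussian disorder, a large susceptibility forces large fluctuations from sample to sample. What connects them here is a lower bound on the susceptibility, in the spirit of Bogoliubov's inequality \cite{Mermin}. We obtain it by shearing the noise and shifting its mean \emph{at the same time}. It is infinitesimal and requires no regularity of the minimizer.

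\medskip

The main steps are as follows. Let $v$ be a function of the height that is supported on scale $r$, with $|v|+|\nabla v|\le1$. Let $a$ be the expected integral of a first derivative of $v$ over the surface, per unit area. Perturb the noise by $e^{ip\cdot x}v(y)$. Lemma~\ref{lem:response} implies that the response per unit area is at least of order $a^2/(|p|^2+L^{-2})$, up to a bounded error. The squared responses can be summed by Bessel's inequality, which gives
\begin{equation}\label{eq:outline}
a^4\;L^{-d}\sum_{p\in(\pi/L)\Z^d,\ |p|\le1/r}\big(|p|^2+L^{-2}\big)^{-2}\ \le\ C\,r^n .
\end{equation}
The normalized sum is of order $L^{4-d}$ for $d\le3$ and $\log (L/r)$ for $d=4$. Thus the expected height profile is nearly constant on small scales, and so it cannot concentrate (Theorem~\ref{thm:rough}). The estimate survives the addition of a shallow attractive well. This allows us to treat all boundary conditions at once (Theorem~\ref{thm:uniform}).

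For $d\le3$ our exponent is the Flory exponent obtained in \cite{DEHP} for the harmonic model, and our bound applies to almost all of the bulk. For $d=4$ we obtain a power of $\log L$, where \cite{DEHP} has a power of $\log\log L$. For $n=1$ the exponent is $0.2$, and the predicted value is $0.2083\ldots$; see Table~1 of \cite{DEHP}. The same gain occurs for the random-field $O(N)$ model (Theorem~\ref{thm:spin}). We prove no upper bounds on the height, and we make no claim for $d\ge5$.

\section{Main Results}

\subsection{Notation}

Fix $1\le d\le4$ and $n\ge1$, and let $D=d+n$. We write points of $\R^D$ as $z=(x,y)\in\R^d\times\R^n$. Let $Q_L=(-L,L)^d$, and let $B_r(z)$ be an open Euclidean ball, with $B_r=B_r(0)$. The dimension of a ball will be clear from the context. Positive constants $C,c$ may change from line to line and depend only on the parameters of the model. For $K\ge8$, set
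\[
H(K)\ :=\ \begin{cases}K^{(4-d)/(4+n)}&\text{if }d\le3,\\ (\log K)^{1/(4+n)}&\text{if }d=4.\end{cases}
\]

\subsection{Short Overview of the Plateau Problem mod 2}\label{sec:gmt}

A \emph{chain} is a compactly supported flat chain mod $2$ of finite mass. We use the following standard facts; see \cite{Fleming}, \cite[4.2.26]{Federer} and \cite{White}.
\begin{itemize}
\item[(F1)] A $k$-chain $T$ can be identified with a $k$-rectifiable set, up to null sets. Addition is symmetric difference, the mass is $|T|=\mathcal H^k(T)$, and the push-forward under a diffeomorphism is the image set.
\item[(F2)] Chains of bounded mass, with a given boundary of finite mass and with support in a fixed closed ball, form a compact set in the flat topology. Riemannian area is lower semicontinuous on this set.
\item[(F3)] (Slicing.) If $\phi$ is $1$-Lipschitz, then for almost every $s$ the boundary of $T\cap\{\phi<s\}$ is the sum of $\partial T\cap\{\phi<s\}$ and a chain in $\{\phi=s\}$ of mass at most $\frac{d}{ds}|T\cap\{\phi<s\}|$.
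\item[(F4)] (Isoperimetry.) For $k\ge2$, a $(k-1)$-cycle $S$ in a closed ball bounds a chain in that ball of mass at most $C|S|^{k/(k-1)}$.
\item[(F5)] (Deformation.) For $\epsilon>0$, a $k$-chain $T$ with $|\partial T|<\infty$ has the same boundary as $S_1+S_2$. Here $S_1$ is a sum of distinct $k$-faces of a cubical grid of mesh $\epsilon$, $|S_2|\le C\epsilon|\partial T|$, and both chains lie within distance $C\epsilon$ of $\spt T$.
\item[(F6)] (Homotopy and constancy.) Let $\pi(x,y)=(x,0)$. If $S$ is a cycle in $\{|y|\le t\}$, then $S+\pi_\#S$ bounds a chain of mass at most $Ct|S|$ in the convex hull of $\spt S\cup\pi(\spt S)$. A $d$-chain in $\R^d$ whose boundary lies in $\partial Q_L$ is either $0$ or $Q_L$.
\end{itemize}

Let $A(T)$ be the area of a $d$-chain $T$ in a given Riemannian metric. We say that $T$ is \emph{minimizing in} an open set $U$ if $A(T)\le A(T+Z)$ for all $d$-cycles $Z$ supported in $U$. The \emph{Plateau problem of size $L$} is to minimize $A$ among chains with boundary $\Gamma_L:=\partial Q_L\times\{0\}$. By (F6), every such chain projects onto $Q_L$. In particular, its part above $Q_{L/2}$ has mass at least $L^d$.

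\subsection{Assumptions}

Let $W=(W^1,\dots,W^\ell)$ be a vector of independent white noises on $\R^D$, viewed as random distributions. The metric is
\[
g(z)\ =\ G(\xi(z)),\qquad \xi(z)\ =\ W\big(q(z-\cdot)\big)\in\R^\ell .
\]

\begin{assumption}\label{ass}
The kernel $q$ and the map $G$ satisfy the following conditions.
\begin{itemize}
\item[(A1)] $q\in C_c^\infty(B_1)$, $q\ge0$ and $\int q=1$.
\item[(A2)] $G$ is a $C^3$ map from $\R^\ell$ to symmetric $D\times D$ matrices. Its derivatives of orders one to three are bounded, and $\lambda I\le G\le\lambda^{-1}I$ for some $\lambda>0$.
\item[(A3)] $\partial_1G(u)$ is positive definite for every $u\in\R^\ell$.
\end{itemize}
\end{assumption}

Let $\kappa(M)>0$ be the minimum over $|u|\le M$ of the least eigenvalue of $\partial_1G(u)$, and define
\[
\omega(t)\ :=\ \inf_{M\ge1}\Big(\frac t{\kappa(M)}+\frac1{M^2}\Big).
\]
This function is nondecreasing, $\omega(1)>0$, and $\omega(t)\to0$ as $t\downarrow0$. The assumptions are preserved by rotations of $\R^D$, so the choice of the plane $\R^d\times\{0\}$ is no restriction.

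\subsection{Roughness bounds for area minimizers}

Assumption~\ref{ass} is in force from now on.

\begin{thm}\label{thm:rough}
Let $L\ge8$, $h\ge1$ and $y_0\in\R^n$. There is a random variable $X$ with
\[
\E X\ \le\ C\,L^d\,\omega\big(h/H(L)\big)
\]
such that, almost surely, every solution $T$ of the Plateau problem of size $L$ satisfies $|T\cap(Q_{L/2}\times B_h(y_0))|\le X$.
\end{thm}

\begin{proof}
This is the case $w=0$, $\tau=0$ of Lemma~\ref{lem:slab} below.
\end{proof}

In particular, if $h=o(H(L))$, then the fraction of the area above $Q_{L/2}$ that lies within distance $h$ of the plane tends to zero in mean. In the next result, the boundary and the plane may depend on the metric in an arbitrary way.

\begin{thm}\label{thm:uniform}
Almost surely, for every $h>0$,
\[
\lim_{R\to\infty}\ R^{-d}\ \sup_{T,\,\Pi}\ \big|\{z\in T\cap B_R:\ \operatorname{dist}(z,\Pi)<h\}\big|\ =\ 0 .
\]
The supremum is over all affine $d$-planes $\Pi$, and all $d$-chains $T$ that are minimizing in $B_{4R}$ and have no boundary there.
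\end{thm}

The proof is given in Section~\ref{sec:uniform}. An \emph{entire minimizer} is a locally finite $d$-cycle whose restriction to each ball is minimizing in that ball.

\begin{cor}[Liouville property]
Almost surely, every entire minimizer has zero area density in every slab of bounded width around a $d$-plane. No nonzero entire minimizer lies within bounded distance of a $d$-plane.
\end{cor}

\begin{proof}
The first claim follows from Theorem~\ref{thm:uniform}. For the second, Lemma~\ref{lem:density}(b) gives $|T\cap B_R|\ge cR^d$ for large $R$ whenever $T\ne0$.
\end{proof}

\subsection{Examples}

\subsubsection{Conformal and Anisotropic Metrics}
Take $G(u)=(2+\arctan u_1)\,G_0(u_2,\dots,u_\ell)$, where $G_0$ satisfies (A2). The choice $G_0=I$ gives a conformally flat metric. Here $\kappa(M)\ge cM^{-2}$, so $\omega(t)\le C\sqrt t$ for $t\le1$. For hypersurfaces in $\R^3$, $\R^4$ and $\R^5$, the roughness scales in Theorem~\ref{thm:rough} are $L^{2/5}$, $L^{1/5}$ and $(\log L)^{1/5}$. For two-dimensional surfaces in $\R^4$, the scale is $L^{1/3}$.

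\subsubsection{Random-Field $O(N)$ Model}
The method also applies when the shear is replaced by a rotation of spins. Let $N\ge2$, $\varepsilon>0$ and $\Lambda=\{1,\dots,L\}^d$. Let $(\zeta_x)$ be independent standard Gaussian vectors in $\R^N$. For spins $\sigma_x\in S^{N-1}$ that agree with a boundary condition $b$ outside $\Lambda$, consider the energy
\[
-\sum_{x\sim x',\ \{x,x'\}\cap\Lambda\ne\emptyset}\sigma_x\cdot\sigma_{x'}\ -\ \varepsilon\sum_{x\in\Lambda}\zeta_x\cdot\sigma_x .
\]
Let $\langle\cdot\rangle^b$ denote the Gibbs state at inverse temperature $\beta\in(0,\infty)$. Aizenman and Wehr \cite{AW} proved that there is no spontaneous magnetization for $d\le4$. Dario, Harel and Peled \cite{DHP} gave rates, namely an inverse power of $L$ for $d\le3$ and an inverse power of $\log\log L$ for $d=4$.

\begin{thm}\label{thm:spin}
For $L\ge3$, with a constant $C$ that depends only on $N$ and $\varepsilon$,
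\[
\E\sup_b\Big|L^{-d}\sum_{x\in\Lambda}\langle\sigma_x\rangle^b\Big|\ \le\ C\begin{cases}L^{-(4-d)/8}&\text{if }d=2,3,\\ (\log L)^{-1/4}&\text{if }d=4.\end{cases}
\]
\end{thm}

The proof, in Section~\ref{sec:spin}, is short and can be read independently of the rest.

\section{Key ingredients of the proofs}

\subsection{The Minimal Area as a Function of the Noise}\label{sec:energy}

For a $d$-plane $P$ with orthonormal basis $(f_i)$ and a $D\times D$ matrix $B$, put
\[
\alpha(u,B,P)\ :=\ \det\big(\langle G(u)Bf_i,Bf_j\rangle\big)_{i,j}^{1/2}.
\]
On $\{\|B-I\|\le1/2\}$, this function and its derivatives in $(u,B)$ up to order three are uniformly bounded. Jacobi's formula and (A3) give
\begin{equation}\label{eq:mono}
\partial_{u_1}\alpha(u,I,P)\ \ge\ c\,\kappa(M)\qquad\text{for }|u|\le M .
\end{equation}

Throughout this section, fix $L\ge8$, $\tau\in[0,1/64]$, and a deterministic \emph{well} $w\in C_c^\infty(\R^D)$ such that
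\begin{equation}\label{eq:well}
w\ge0,\qquad w+|\nabla_yw|+|\nabla_y^2w|\ \le\ \tau .
\end{equation}
Set $K=\min(L,\tau^{-1/2})$ and $H=H(K)$. Writing $P_z$ for the approximate tangent plane of $T$, define
\[
A_w(T):=\int_T(1-w)\,\alpha(\xi(z),I,P_z)\,d\Hd(z),\qquad \En(W)=\En_w(W):=\min_{\partial T=\Gamma_L}A_w(T).
\]
Thus $A_w$ is the area in the metric $(1-w)^{2/d}g$, and $A_0=A$. In this section, ``minimizer'' refers to this problem. The following two properties are proved in Section~\ref{sec:apriori}, which does not use the present section.
\begin{itemize}
\item[(P1)] For every smooth field $\xi$, minimizers exist. Each minimizer $T$ satisfies $\spt T\subset B_{C_0L}$, $|T|\le CL^d$, and $|T\cap B_r(z)|\le Cr^d$ for all $z$ and $r$.
\item[(P2)] There is a random function $\Xi\ge1$, constant on unit lattice cubes and with all moments finite, such that $|W(f)|\le C\,\Xi(z)\|f\|_{C^D}$ for all $f\in C_c^\infty(B_3(z))$. There is a random variable $Y$ with $\E Y\le CL^d$ such that $\int_T\Xi^2\,d\Hd\le Y$ for every minimizer $T$.
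\end{itemize}
For a scalar function $f$, we write $W+f$ for the noise in which $f$ is added to $W^1$. To a minimizer $T$ we attach the measure
\[
\mu_T\ :=\ (1-w)\,\partial_{u_1}\alpha(\xi,I,P_z)\,\Hd|_T,\qquad 0\le\mu_T\le C\Hd|_T .
\]

\begin{lem}\label{lem:derivative}
\emph{(a)} For $t>0$, $\ \mathbb P(|\En-\E\En|>t)\le2\exp(-ct^2/L^d)$.

\emph{(b)} Let $f\in C_c^\infty(\R^D)$. Almost surely, $\partial_f\En:=\frac d{du}\En(W+uf)|_{u=0}$ exists, and it equals $\int q*f\,d\mu_T$ for every minimizer $T$.

\emph{(c)} The function $\Phi(u)=\E\,\En(W+uf)$ is smooth, and $\Phi''(0)=\E[W^1(f)\,\partial_f\En]$.
\end{lem}

\begin{proof}
Let $f\in L^2(\R^D;\R^\ell)$. By Jensen's inequality and (P1), a minimizer $T$ for any field satisfies
\[
\int_T|q*f|\,d\Hd\ \le\ |T|^{1/2}\Big(\int_Tq*|f|^2\,d\Hd\Big)^{1/2}\ \le\ CL^{d/2}\|f\|_2 .
\]
Using the minimizer for each of two fields as a competitor for the other, we get $|\En(W+f)-\En(W)|\le CL^{d/2}\|f\|_2$. Gaussian concentration \cite{Bogachev} gives (a).

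The map $u\mapsto\En(W+uf)$ is Lipschitz, so it is differentiable almost everywhere. By Fubini's theorem and the Cameron--Martin theorem, it is almost surely differentiable at $0$. For any minimizer $T$,
\[
\En(W+uf)\ \le\ \En(W)+u\int q*f\,d\mu_T+O(u^2).
\]
Taking both signs of $u$ proves (b). Finally, $\partial_f\En$ is bounded, and by dominated convergence and the Cameron--Martin formula,
\[
\Phi'(u)\ =\ \E\big[\partial_f\En\ \exp\big(uW^1(f)-u^2\|f\|_2^2/2\big)\big].
\]
This gives (c).
\end{proof}

We write $m(f):=\E\,\partial_f\En$. By (b), $m$ is linear, and $0\le m(f)\le CL^d\|f\|_\infty$ for $f\ge0$.

\subsection{A Response Inequality}

Fix $\chi_0\in C_c^\infty(Q_1;[0,1])$ with $\chi_0=1$ on $Q_{7/8}$, and let $\chi(x)=\chi_0(x/L)$.

\begin{lem}\label{lem:response}
Let $p\in\R^d$ with $|p|\le1$, and let $k=|p|+1/L$. Let $\eta(x)$ be either $\chi(x)\cos(p\cdot x)$ or $\chi(x)\sin(p\cdot x)$. Let $e\in\R^n$ be a unit vector, and let $v\in C_c^\infty(\R^n)$ satisfy $|v|+|\nabla v|\le V$. Put $\theta(x,y)=\eta(x)v(y)$. Then for every $t\in\R$,
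\begin{equation}\label{eq:response}
t^2\,\E\big[W^1(\theta)\,\partial_\theta\En\big]\ \le\ 2t\,m(\eta^2\partial_ev)+CL^d\big(k^2+\tau+t^2V^2\big).
\end{equation}
\end{lem}

\begin{proof}
Note that $|\eta|\le1$ and $|\nabla^j\eta|\le Ck$ for $1\le j\le D$. Consider the shear
\[
\psi_s(x,y)\ =\ (x,\ y+s\eta(x)e),
\]
where $|s|\le1/2$ is so small that $\|\nabla\psi_s-I\|\le1/2$. It fixes $\Gamma_L$ and preserves Lebesgue measure. Hence $W_s(f):=W(f\circ\psi_s)$ is again a white noise.

Let $T$ be a minimizer for $W$. We use $\psi_s(T)$ as a competitor for the noise $W_s+st\theta$. The field generated by this noise, evaluated at $\psi_s(z)$, is
\[
u_s(z)\ =\ W(f_{s,z})+st\,(q*\theta)(\psi_s(z))\,e_1 .
\]
Here $e_1$ is the first basis vector of $\R^\ell$, and
\[
f_{s,z}(x',y')\ =\ q\big(x-x',\ y-y'+s(\eta(x)-\eta(x'))e\big).
\]
By the area formula,
\begin{equation}\label{eq:competitor}
\En(W_s+st\theta)\ \le\ \int_T J(s,z)\,d\Hd(z),\qquad J(s,z):=\big(1-w(\psi_s(z))\big)\,\alpha\big(u_s(z),\nabla\psi_s(z),P_z\big),
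\end{equation}
with equality at $s=0$.

The function $f_{s,z}$ is supported in $B_3(z)$. Each derivative in $s$ produces a factor $\eta(x)-\eta(x')$, whose $C^D$ norm in $x'$ is $O(k)$ on this ball. So (P2) gives $|\partial_s^jW(f_{s,z})|\le Ck^j\Xi(z)$ for $j\le3$. At $s=0$ we therefore have
\[
\partial_su_s=O(k\Xi+|t|V),\qquad \partial_s^2u_s=2t\,\eta\;q*(\eta\,\partial_ev)\,e_1+O(k^2\Xi).
\]
Moreover, $\eta\;q*(\eta\,\partial_ev)=q*(\eta^2\partial_ev)+O(kV)$. The matrix $\nabla\psi_s$ is affine in $s$, with slope $O(k)$. The first two $s$-derivatives of $w\circ\psi_s$ are $O(\tau)$. By the chain rule and Young's inequality,
\[
\partial_s^2J(0,z)\ \le\ 2t\,(1-w)\,\partial_{u_1}\alpha\ \,q*(\eta^2\partial_ev)+C\big(k^2\Xi^2+\tau+t^2V^2\big).
\]
We also have $|\partial_s^3J(s,z)|\le C'\,\Xi(z)^3$, where $C'$ may depend on $t$, $v$ and $w$.

Add \eqref{eq:competitor} for $s$ and $-s$. The terms of first order cancel. By Lemma~\ref{lem:derivative}(b), (P1) and (P2), almost surely
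\begin{multline*}
\En(W_s+st\theta)+\En(W_{-s}-st\theta)-2\En(W)\\
\le\ s^2\Big(2t\,\partial_{\eta^2\partial_ev}\En+Ck^2Y+C(\tau+t^2V^2)L^d\Big)+CC'|s|^3L^d\sup_{B_{C_0L}}\Xi^3 .
\end{multline*}
The supremum is a maximum of finitely many integrable variables. The expectation of the left side is $\Phi(st)+\Phi(-st)-2\Phi(0)$, where $\Phi(u)=\E\,\En(W+u\theta)$. Divide by $s^2$, let $s\to0$, and apply Lemma~\ref{lem:derivative}(c).
\end{proof}

\subsection{Summation over Wave Vectors}

\begin{lem}\label{lem:sum}
Let $1\le r\le H$. Let $v\in C_c^\infty(\R^n)$ be supported in $\overline{B_{6r}(y_0)}$ and satisfy $|v|+|\nabla v|\le V$. Then for every unit vector $e\in\R^n$,
\[
|m(\chi^2\partial_ev)|\ \le\ C\,L^d\,V\,r^{n/4}\,H^{-1-n/4}.
\]
\end{lem}

\begin{proof}
Let $a=L^{-d}m(\chi^2\partial_ev)$ and $\mathcal P=\{p\in(\pi/L)\Z^d:|p|\le1/r\}$. For $p\in\mathcal P$, let $\theta_1,\theta_2$ be the two functions $\theta$ of Lemma~\ref{lem:response}, and put
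\[
\hat b(p):=\partial_{\theta_1}\En+i\,\partial_{\theta_2}\En,\qquad X_p:=L^{-d}\sum_{j=1,2}\E\big[W^1(\theta_j)\,\partial_{\theta_j}\En\big].
\]
Add the two inequalities \eqref{eq:response}. Since $\cos^2+\sin^2=1$ and $k^2+\tau\le C(|p|^2+K^{-2})$,
\[
t^2\big(|X_p|+CV^2\big)+2ta+C(|p|^2+K^{-2})\ \ge\ 0\qquad\text{for all }t\in\R .
\]
The discriminant is nonpositive, so $a^2\le C(|p|^2+K^{-2})(|X_p|+V^2)$. By the Cauchy--Schwarz inequality,
\[
X_p^2\ \le\ L^{-2d}\|\chi v\|_2^2\ \E|\hat b(p)|^2\ \le\ CV^2r^nL^{-d}\,\E|\hat b(p)|^2 .
\]
Since $r\le L$, we have $\#\mathcal P\le CL^d$. Therefore
\begin{equation}\label{eq:summed}
a^4\sum_{p\in\mathcal P}(|p|^2+K^{-2})^{-2}\ \le\ CV^4L^d+CV^2r^nL^{-d}\ \E\sum_{p\in\mathcal P}|\hat b(p)|^2 .
\end{equation}

We first bound the right side. By Lemma~\ref{lem:derivative}(b), almost surely $\hat b(p)=\int e^{ip\cdot x}b(x)\,dx$ for all $p\in\mathcal P$, where $T$ is any minimizer and
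\[
b(x)\ =\ \chi(x)\int v(y)\int q\big(z-(x,y)\big)\,\mu_T(dz)\,dy .
\]
Let $b_r(x)$ be the average of $b$ over $B_r(x)$. This function is supported in $Q_{2L}$. By (P1),
\[
|b_r(x)|\ \le\ CVr^{-d}\,\big|T\cap\big(B_{r+1}(x)\times B_{6r+1}(y_0)\big)\big|\ \le\ CV .
\]
For $|p|\le1/r$, averaging multiplies $\hat b(p)$ by a real number that is at least $\cos1$. Bessel's inequality on $Q_{2L}$ therefore gives $\sum_{\mathcal P}|\hat b(p)|^2\le CV^2L^{2d}$. Thus the right side of \eqref{eq:summed} is at most $CV^4r^nL^d$.

For the left side, note that at least $c(Ls)^d$ points of $(\pi/L)\Z^d$ satisfy $|p|\le s$, for every $s>0$. If $d\le3$, then $r\le K$, and the points with $|p|\le1/K$ contribute at least $cL^dK^{4-d}$. If $d=4$, then $r\le\sqrt K$, and
\[
\sum_{p\in\mathcal P}(|p|^2+K^{-2})^{-2}\ \ge\ \int_{1/K}^{1/r}\#\{p\in\mathcal P:|p|\le s\}\,s^{-5}\,ds\ \ge\ cL^4\log K .
\]
In both cases the sum is at least $cL^dH^{4+n}$. Hence $a^4\le CV^4r^nH^{-4-n}$.
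\end{proof}

\subsection{Area in a Slab}

\begin{lem}\label{lem:slab}
Let $h\ge1$, $y_0\in\R^n$ and $\mathcal S=Q_{3L/4}\times B_h(y_0)$. There is a random variable $X$ with $\E X\le CL^d\omega(h/H)$ such that, almost surely, $|T\cap\mathcal S|\le X$ for every minimizer $T$.
\end{lem}

\begin{proof}
By (P1) we may assume $h\le H$. Fix a nonnegative $\rho\in C_c^\infty(B_3)$ on $\R^n$ with $\rho=1$ on $B_2$. Set
\[
\rho_r(y)=r^{-n}\rho\big((y-y_0)/r\big),\qquad v_r(y)=\int_r^{2r}(y-y_0)\,\rho_s(y)\,\frac{ds}s .
\]
Since $\operatorname{div}((y-y_0)\rho_s)=-s\,\partial_s\rho_s$, we have $\operatorname{div}v_r=\rho_r-\rho_{2r}$. For $r\ge1$, the components of $v_r$ satisfy the hypotheses on $v$ in Lemma~\ref{lem:sum} with $V=Cr^{1-n}$. Hence $u(r):=L^{-d}m(\chi^2\rho_r)$ obeys
\[
|u(r)-u(2r)|\ \le\ Cr^{-n}(r/H)^{1+n/4}\qquad\text{for }1\le r\le H .
\]
In addition, $u(r)\le Cr^{-n}$ for all $r$. Summing over those $r_j=2^jh$, $j\ge0$, with $r_j\le H$, we get
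\begin{equation}\label{eq:weighted}
h^nu(h)\ \le\ C\Big(\frac hH\Big)^n+C\sum_j\frac h{r_j}\Big(\frac{r_j}H\Big)^{1+n/4}\ \le\ C\,\frac hH .
\end{equation}

The function $h^n\,q*(\chi^2\rho_h)$ is nonnegative, and it equals $1$ on $\mathcal S$. So $\mu_T(\mathcal S)\le h^n\partial_{\chi^2\rho_h}\En$. Split $T\cap\mathcal S$ according to whether $|\xi|\le M$. By \eqref{eq:mono}, the bound $|\xi|\le C\Xi$, and (P2),
\[
|T\cap\mathcal S|\ \le\ \frac{C}{\kappa(M)}\,h^n\,\partial_{\chi^2\rho_h}\En+\frac{C}{M^2}\,Y\ =:\ X .
\]
Take expectations, insert \eqref{eq:weighted}, and choose $M$ to attain the infimum defining $\omega(h/H)$ up to a factor of two.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

Here we prove (P1) and (P2). The only property of $A_w$ used in the density estimates is that $c|T|\le A_w(T)\le C|T|$ for all chains.

\subsection{A priori estimates for the density}

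Bounds of the following type are classical; compare \cite{Young}. We give the proof because we need an upper bound that does not depend on the chain outside the ball. This is where coefficients mod $2$ are used.

\begin{lem}\label{lem:density}
Let $T$ be minimizing in $U$ for $A_w$.

\emph{(a)} If $B_{4r}(z)\subset U$ and $|\partial T\cap B_s(z)|\le Cs^{d-1}$ for $s\le2r$, then $|T\cap B_r(z)|\le C'r^d$, where $C'$ depends only on $C$ and the model.

\emph{(b)} If $z\in\spt T$ and $B_r(z)\subset U\setminus\spt\partial T$, then $|T\cap B_r(z)|\ge cr^d$.
\end{lem}

\begin{proof}
Let $T_s=T\cap B_s(z)$ and $f(s)=|T_s|$. If a chain $S$ in $U$ has the same boundary as $T_s$, then comparison of $T$ with $T+T_s+S$ gives $f(s)\le C|S|$.

(a) By (F3), $|\partial T_s|\le f'(s)+Cs^{d-1}$ for almost every $s\in(r,2r)$. Apply (F5) with $\epsilon\le c_1s$, where $c_1$ is so small that the new chains lie in $B_{2s}(z)$. This ball contains at most $C(s/\epsilon)^D$ faces of the grid. Hence
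\[
f(s)\ \le\ C_1s^D\epsilon^{-n}+C_1\epsilon\big(f'(s)+s^{d-1}\big).
\]
Suppose that $f(r)\ge C_2r^d$, since otherwise there is nothing to prove. Choose $\epsilon=(4C_1s^D/f(s))^{1/n}$. If $C_2$ is large, then $\epsilon\le c_1s$ and $C_1\epsilon s^{d-1}\le f(s)/4$. It follows that $f(s)\le2C_1\epsilon f'(s)$, that is,
\[
f'(s)\,f(s)^{-1-1/n}\ \ge\ c\,s^{-D/n}.
\]
Since $f$ is monotone, integration over $(r,2r)$ gives $f(r)^{-1/n}\ge cr^{-d/n}$.

(b) We have $f(s)>0$ for $s>0$. If $d\ge2$, then (F3) and (F4) give $f\le C(f')^{d/(d-1)}$, so $(f^{1/d})'\ge c$ almost everywhere in $(0,r)$. If $d=1$, then $\partial T_s\ne0$ for almost every $s$, because otherwise $T_s$ could be removed. So $f'\ge1$. Integrate in either case.
\end{proof}

\begin{proof}[Proof of (P1)]
By (F2), there is a minimizer $T$ among chains with boundary $\Gamma_L$ supported in $\overline{B_R}$, for each large $R$. Comparison with the flat cube gives $|T|\le CL^d$. By Lemma~\ref{lem:density}(b), $\spt T$ avoids the shell $\{C_0L\le|z|\le R-C_0L\}$ if $C_0$ is large. The part of $T$ outside this shell is then a cycle, and it vanishes by minimality. So $\spt T\subset B_{C_0L}$, and the minimum does not depend on large $R$. This proves existence, and the argument applies to every minimizer. Lemma~\ref{lem:density}(a) with $U=\R^D$ gives the last bound.
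\end{proof}

\subsection{A priori estimates for the noise along a minimizer}

The next proof uses the usual counting argument for greedy lattice animals \cite{CGGK}.

\begin{proof}[Proof of (P2)]
For a unit lattice cube $\square$, let $\square^*$ be the concentric open cube of side $8$. Define
\[
\Xi_\square\ :=\ 1+\sum_{i=1}^\ell\|W^i\|_{H^{-D}(\square^*)},
\]
and let $\Xi(z)=\Xi_\square$ on the half-open cube $\square$. The embedding $H_0^D(\square^*)\subset L^2(\square^*)$ is Hilbert--Schmidt, so $\Xi_\square$ is finite. By Fernique's theorem, $\E\exp(c\Xi_\square^2)<\infty$. The bound on $|W(f)|$ holds by duality.

The cubes split into $8^D$ classes, within each of which the $\Xi_\square$ are independent and identically distributed. By H\"older's inequality, $\E\exp(c\sum_{\square\in\mathcal A}\Xi_\square^2)\le C^{\#\mathcal A}$ for every finite set $\mathcal A$ of cubes, with a smaller $c$. Call two cubes adjacent if their closures meet. There are at most $C^j$ connected sets of at most $j$ cubes that contain a given cube at the origin. Let $Y_j$ be the maximum of $\sum_{\mathcal A}\Xi_\square^2$ over these sets. A union bound and Jensen's inequality give $\E Y_j\le Cj$.

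Let $T$ be a minimizer. Let $\mathcal A$ consist of the cubes whose closures meet $\spt T\cup(\overline{Q_L}\times\{0\})$. At most $CL^d$ of them are within distance $1$ of $\Gamma_L$ or meet $\overline{Q_L}\times\{0\}$. By Lemma~\ref{lem:density}(b), each of the others has mass at least $c$ in its unit neighbourhood. Hence $\#\mathcal A\le j:=\lceil CL^d\rceil$. The set $\mathcal A$ is connected, because a component not meeting $\overline{Q_L}\times\{0\}$ would carry a nonzero cycle that could be removed from $T$. Each cube carries mass at most $C$ by (P1). Thus $\int_T\Xi^2\,d\Hd\le CY_j=:Y$.
\end{proof}

\section{Bounds Uniform in the Boundary Condition}\label{sec:uniform}

A minimizer with much area in a slab must be nearly flat in some large box. It is then nearly optimal for the Plateau problem in that box, and it would gain too much from a shallow well. This section makes that argument precise.

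\subsection{The gain from a shallow well}

Fix smooth cutoffs with values in $[0,1]$ as follows. The function $\chi_1$ equals $1$ on $Q_{1/2}$ and is supported in $Q_{3/4}$. The function $\chi_2$ equals $1$ on $B_1\subset\R^n$ and is supported in $B_2$. For $h\ge1$ and $\tau\in(0,1/64]$, let
\[
w(x,y)=c_0\,\tau\,\chi_1(x/L)\,\chi_2(y/h),\qquad \Delta(L,\tau,h):=\En_0-\En_w\ \ge\ 0,
\]
where $c_0>0$ is a constant for which \eqref{eq:well} holds. Use a minimizer $T$ of $A_w$ as a competitor for $A$. This gives $\Delta\le C\tau|T\cap(Q_{3L/4}\times B_{2h})|$. By Lemma~\ref{lem:slab}, for $L\ge\tau^{-1/2}$,
\begin{equation}\label{eq:gain}
\E\Delta\ \le\ C\tau L^d\,\omega\big(2h/H(\tau^{-1/2})\big).
\end{equation}

Let $\gamma$ be a rigid motion with linear part $O$, and let $\Delta^\gamma$ be the same quantity for the metric $\gamma^*g$. This metric has the same form as $g$, with $q\circ O$ and $O^{\mathsf T}GO$ in place of $q$ and $G$. Our constants depend only on bounds that are invariant under this change. So \eqref{eq:gain} and Lemma~\ref{lem:derivative}(a) hold uniformly in $\gamma$.

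For each integer $L\ge8$, choose a set $\mathcal G_L$ of at most $L^C$ rigid motions with the following property. Every rigid motion $\gamma$ with $|\gamma(0)|\le L^2$ is within distance $1$ of a member of $\mathcal G_L$, uniformly on $B_{L^2}$. By Lemma~\ref{lem:derivative}(a), a union bound and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{eq:as}
\limsup_{L\to\infty}\ L^{-d}\max_{\gamma\in\mathcal G_L}\Delta^\gamma(L,\tau,h)\ \le\ C\tau\,\omega\big(2h/H(\tau^{-1/2})\big)
\end{equation}
for all rational $\tau\in(0,1/64]$ and all integers $h\ge1$.

\subsection{Nearly flat minimizers}

\begin{lem}\label{lem:flat}
There is a constant $C_3$ with the following property. Let $T$ be minimizing for $A$ in $B_{C_3L}$, with no boundary there. Let $0<\delta<1/4$ and $1\le h\le L$, and suppose that
\[
\spt T\cap(\overline{Q_L}\times\overline{B_L})\ \subset\ \{|y|\le\delta^2L\}.
\]
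Then $\ |T\cap(Q_{L/2}\times B_h)|\le C\tau^{-1}\big(\delta L^d+\Delta(L,\tau,h)\big)$.
\end{lem}

\begin{proof}
Take $C_3\ge C_0$ so large that Lemma~\ref{lem:density}(a) gives $|T\cap(Q_L\times B_L)|\le CL^d$. By (F3), there is $L'\in((1-\delta)L,L)$ such that $T'=T\cap(Q_{L'}\times B_L)$ has boundary $\Sigma$ of mass at most $CL^{d-1}/\delta$. By hypothesis, $\Sigma$ lies in $\partial Q_{L'}\times\{|y|\le\delta^2L\}$. By (F6), there is a chain $S_0$ with
\[
\partial S_0=\Sigma+\pi_\#\Sigma,\qquad |S_0|\le C\delta L^d,
\]
and $\pi_\#T'$ is either $0$ or $Q_{L'}$.

If $\pi_\#T'=0$, then $\partial S_0=\Sigma$. Minimality gives $|T'|\le C\delta L^d$, which proves the claim.

Otherwise, let $S_1=S_0+(Q_L\setminus Q_{L'})\times\{0\}$. Then $\partial S_1=\Sigma+\Gamma_L$ and $|S_1|\le C\delta L^d$. Let $T_L$ solve the Plateau problem of size $L$. By (P1), the cycle $T'+S_1+T_L$ is supported in $B_{C_3L}$. Minimality of $T$ gives $A(T')\le\En_0+C\delta L^d$. The chain $S=T'+S_1$ has boundary $\Gamma_L$, and so
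\[
\En_w\ \le\ A_w(S)\ \le\ \En_0+C\delta L^d-c\tau\,|S\cap(Q_{L/2}\times B_h)| .
\]
Since $S$ and $T'$ differ by a set of mass at most $C\delta L^d$, the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniform}}

Fix a realization for which \eqref{eq:as} holds. Suppose that the conclusion fails for some $h$, which we may take to be an integer. Then there are $\epsilon>0$, radii $R_j\to\infty$, chains $T_j$ and planes $\Pi_j$ for which the mass in the theorem is at least $\epsilon R_j^d$.

Let $\gamma_j$ be a rigid motion that maps $\Pi_0:=\R^d\times\{0\}$ onto $\Pi_j$ and maps $0$ to the point of $\Pi_j$ nearest the origin. Then $|\gamma_j(0)|\le R_j+h$, so $\gamma_j(B_{2R_j})\subset B_{4R_j}$ for large $j$. Define measures on $B_2$ by
\[
\nu_j(E)=R_j^{-d}\,|T_j\cap\gamma_j(R_jE)|,\qquad \nu_j'(E)=\nu_j\big(E\cap\{|y|<h/R_j\}\big).
\]
By Lemma~\ref{lem:density}(a), along a subsequence they converge vaguely to measures $\nu'\le\nu$, and $\nu(B_r(z))\le Cr^d$ whenever $B_{4r}(z)\subset B_2$. The measure $\nu'$ is carried by $\Pi_0$, and $\nu'(\overline{B_{3/2}})\ge\epsilon$. Hence $\nu'=f\,dx$ on $\Pi_0$, with $f$ not almost everywhere zero.

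The restriction of $\nu$ to the complement of $\Pi_0$ is singular with respect to $dx$. By the Lebesgue--Besicovitch differentiation theorem, there is a Lebesgue point $z_0=(x_0,0)\in B_2$ of $f$ such that
\begin{equation}\label{eq:point}
f(x_0)>0,\qquad \lim_{r\to0}r^{-d}\,\nu(B_r(z_0)\setminus\Pi_0)=0 .
\end{equation}

Fix $\delta\in(0,1/4)$ and a rational $\tau\in(0,1/64]$. Choose $\varrho>0$ so small that $B_{(2C_3+7)\varrho}(z_0)\subset B_2$ and
\[
\nu'\big(z_0+Q_{\varrho/4}\times B_\varrho\big)\ \ge\ \tfrac12f(x_0)(\varrho/2)^d,\qquad \nu(\mathcal K)\ <\ c\,(\delta^2\varrho/4)^d .
\]
Here $\mathcal K=\overline{B_{6\varrho}(z_0)}\cap\{|y|\ge\delta^2\varrho/4\}$, and $c$ is the constant of Lemma~\ref{lem:density}(b). This choice is possible by \eqref{eq:point}.

Suppose that $\spt\nu_j$ contains a point of $z_0+\overline{Q_{2\varrho}}\times\overline{B_{2\varrho}}$ with $|y|>\delta^2\varrho/2$. The ball of radius $\delta^2\varrho/4$ around this point lies in $\mathcal K$. Lemma~\ref{lem:density}(b) then gives $\nu_j(\mathcal K)\ge c(\delta^2\varrho/4)^d$. Since $\limsup_j\nu_j(\mathcal K)\le\nu(\mathcal K)$, there is no such point for large $j$.

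Let $L_j=\lfloor\varrho R_j\rfloor$. Choose $\gamma_j'\in\mathcal G_{L_j}$ within distance $1$ of the motion $z\mapsto\gamma_j(R_jz_0+z)$ on $B_{L_j^2}$. For large $j$, the chain $(\gamma_j')^{-1}T_j$ satisfies the hypotheses of Lemma~\ref{lem:flat} for the metric $(\gamma_j')^*g$, with $L=L_j$. Moreover,
\[
\gamma_j\big(R_jz_0+Q_{\varrho R_j/4}\times B_h\big)\ \subset\ \gamma_j'\big(Q_{L_j/2}\times B_{h+1}\big).
\]
Apply Lemma~\ref{lem:flat} with $h+1$ in place of $h$, insert \eqref{eq:as}, and let $j\to\infty$. After division by $\varrho^d$, this gives
\[
f(x_0)\ \le\ C\Big(\frac\delta\tau+\omega\big((2h+2)/H(\tau^{-1/2})\big)\Big).
\]
The constant $C$ does not depend on $\delta$ or $\tau$. Letting first $\delta\to0$ and then $\tau\to0$ gives $f(x_0)=0$, which contradicts \eqref{eq:point}. \qed

\section{Proof of the Result for the Random-Field $O(N)$ Model}\label{sec:spin}

For an additional field $f=(f_x)_{x\in\Lambda}$, add $-\sum_xf_x\cdot\sigma_x$ to the energy. Let $F^b(f)=-\beta^{-1}\log Z$ be the resulting free energy, and let $F(f)$ be the free energy with periodic boundary conditions. Both are concave in $f$, and $|F^b(f)-F(f)|\le CL^{d-1}$. Superscripts on $\sigma_x$ and $\zeta_x$ denote components.

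\subsection{Response in a uniform field}

Let $h\in(0,1)$, and let $\langle\cdot\rangle$ be the periodic Gibbs state in the field $f\equiv he_1$. The mean magnetization $\bar m:=\E\langle\sigma_x^1\rangle$ does not depend on $x$. It is nonnegative, because $\E F(he_1)$ is concave and even in $h$.

\begin{lem}\label{lem:spin}
We have $\bar m\le Ch^{(4-d)/(4+d)}$ for $d\le3$, and $\bar m\le C(\log(1/h))^{-1/4}$ for $d=4$.
\end{lem}

\begin{proof}
We may assume $\bar m>0$. Let $\eta$ be a real function on the torus. Let $\mathcal R_s$ rotate the vector at each site $x$ by the angle $s\eta_x$ in the $(e_1,e_2)$-plane. Then $\mathcal R_s\zeta$ has the law of $\zeta$.

Consider the model with disorder $\mathcal R_s\zeta$ and field $he_1+st\eta e_2$. In the Gibbs variational principle, use the image of $\langle\cdot\rangle$ under $\mathcal R_s$ as a trial state. The entropy and the disorder term do not change. So the free energy exceeds $F(he_1)$ by at most the thermal average of
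\[
-\sum_{x\sim x'}\big((\mathcal R_s\sigma)_x\cdot(\mathcal R_s\sigma)_{x'}-\sigma_x\cdot\sigma_{x'}\big)-h\sum_x\big((\mathcal R_s\sigma)_x^1-\sigma_x^1\big)-st\sum_x\eta_x(\mathcal R_s\sigma)_x^2 .
\]
At $s=0$, the second derivative of this expression is at most
\[
\sum_{x\sim x'}(\eta_x-\eta_{x'})^2+(h-2t)\sum_x\eta_x^2\,\sigma_x^1 .
\]
Let $\Phi(u)=\E F(he_1+u\eta e_2)$. Add the bounds for $s$ and $-s$, take expectations, divide by $s^2$ and let $s\to0$. This gives
\[
t^2\Phi''(0)\ \le\ \sum_{x\sim x'}(\eta_x-\eta_{x'})^2+(h-2t)\,\bar m\sum_x\eta_x^2 .
\]
Put $a_x=\langle\sigma_x^2\rangle$. Gaussian integration by parts gives
\[
\Phi''(0)\ =\ -\varepsilon^{-1}\,\E\Big[\Big(\sum_x\eta_x\zeta_x^2\Big)\Big(\sum_x\eta_xa_x\Big)\Big].
\]

Now add the inequalities for $\eta_x=\cos(p\cdot x)$ and $\eta_x=\sin(p\cdot x)$, where $p\in(2\pi/L)\Z^d\cap(-\pi,\pi]^d$. Let $\hat a(p)=\sum_xe^{ip\cdot x}a_x$. By the Cauchy--Schwarz inequality,
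\[
t^2\,\varepsilon^{-1}L^{-d/2}\big(\E|\hat a(p)|^2\big)^{1/2}-2t\bar m+|p|^2+h\bar m\ \ge\ 0\qquad\text{for all }t\in\R .
\]
The discriminant is nonpositive, so $\varepsilon^2\bar m^4(|p|^2+h\bar m)^{-2}\le L^{-d}\,\E|\hat a(p)|^2$. Since $|a_x|\le1$, Parseval's identity yields
\[
\varepsilon^2\,\bar m^4\;L^{-d}\sum_p\big(|p|^2+h\bar m\big)^{-2}\ \le\ 1 .
\]
For $0<s\le1$, at least $c(Ls)^d$ wave vectors satisfy $|p|\le s$. As in Lemma~\ref{lem:sum}, the normalized sum is therefore at least $c(h\bar m)^{(d-4)/2}$ for $d\le3$, and at least $c\log(1/h)$ for $d=4$. Both claims follow.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spin}}

Let $\Delta=F(0)-F(he_1)$. By concavity, for every boundary condition $b$,
\[
h\sum_x\langle\sigma_x^1\rangle^b\ \le\ F^b(0)-F^b(he_1)\ \le\ \Delta+CL^{d-1}.
\]
Concavity also gives $\E\Delta\le hL^d\bar m$. By the Gaussian Poincar\'e inequality, $\operatorname{Var}\Delta\le4\varepsilon^2L^d$. Since $d\ge2$, the positive part satisfies $\E\Delta^+\le hL^d\bar m+CL^{d-1}$. The same argument applies to each of the $2N$ directions $\pm e_i$. Hence
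\[
\E\sup_b\Big|L^{-d}\sum_x\langle\sigma_x\rangle^b\Big|\ \le\ C\Big(\bar m+\frac1{hL}\Big).
\]
Insert Lemma~\ref{lem:spin}, with $h=L^{-(4+d)/8}$ for $d=2,3$ and $h=L^{-1/2}$ for $d=4$. No constant depends on $\beta$. \qed

\end{document}
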